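# The diluted spin glass at critical temperature: fluctuations and universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Viana–Bray spin glass on a sparse random graph at its critical temperature. After subtraction of an explicit spin-independent sum, its free energy has variance $\frac16\log N+O(1)$ and satisfies a Gaussian CLT. The overlap has scale $N^{-1/3}$, and its quenched law converges to the same random measure as in the critical Sherrington–Kirkpatrick model. We also show that at the Kesten–Stigum threshold, the best test between the two-community block model and an Erdős–Rényi graph has error $N^{-1/48+o(1)}$. The proof extends the critical reweighting of Du and Huang to fractional powers of the partition function, and carries the resulting overlap localization from Gaussian to Poisson disorder.

## 1. Introduction and main results

The Viana–Bray model [VB85] is the basic mean-field spin glass in which each spin has a bounded average number of neighbors. Fix $d>1$ and a bounded symmetric random variable $J$. Independently for each pair $e=\{i,j\}\subset[N]$, draw $n_e\sim\mathrm{Poisson}(d/N)$ and i.i.d. copies $J_{e,1},\dots,J_{e,n_e}$ of $J$. For $\sigma\in\{\pm1\}^N$ write $\sigma_e=\sigma_i\sigma_j$, and set
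$$
H_N(\sigma)=\sum_e\sum_{r\le n_e}J_{e,r}\sigma_e,\qquad
F_N=\log\Big(2^{-N}\sum_\sigma e^{\beta H_N(\sigma)}\Big)-\sum_e\sum_{r\le n_e}\log\cosh(\beta J_{e,r}).
$$
The subtracted term is a compound Poisson sum that does not involve the spins. Its fluctuations have order $\sqrt N$ and would hide the phase transition. Let $\langle\cdot\rangle$ denote the average over independent samples $\sigma^1,\sigma^2,\dots$ from the Gibbs measure proportional to $e^{\beta H_N}$. Their overlaps are $R_{a,b}=(\sigma^a,\sigma^b)/N$, and we abbreviate $R=R_{1,2}$.

The critical temperature is determined by
$$
d\,\mathbb E\tanh^2(\beta J)=1. \tag{1.1}
$$
When the left side is less than one, $F_N$ has fluctuations of order one and $R$ has order $N^{-1/2}$ [GT04, Kös06]. The limit theorems describing this phase degenerate as (1.1) is approached.

For the Sherrington–Kirkpatrick (SK) model, physicists predicted a critical overlap of order $N^{-1/3}$ and a critical free energy variance of $\frac16\log N$ [PRS93, Asp08]. Du and Huang proved both predictions [DH26a]. They also showed that the quenched law of $N^{1/3}R$ converges to a random probability measure $\mathfrak P$ built from the $\mathrm{Airy}_1$ point process [DH26b]. Diluted models are expected to lie in the same universality class, but to our knowledge neither critical scale was known for any model of bounded average degree. We prove this universality.

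**Theorem 1.1.** *Assume (1.1).*

*(a) $\mathbb EF_N=-\frac1{12}\log N+O(1)$ and $\operatorname{Var}(F_N)=\frac16\log N+O(1)$.*

*(b) $\big(\frac16\log N\big)^{-1/2}\big(F_N+\frac1{12}\log N\big)\xrightarrow{d}\mathcal N(0,1)$.*

**Theorem 1.2.** *Assume (1.1), and let $\mu_N$ be the law of $N^{1/3}R$ under $\langle\cdot\rangle$.*

*(a) The random measure $\mu_N$ converges in distribution to $\mathfrak P$, in the weak topology.*

*(b) For each integer $p\ge1$, $N^{p/3}\mathbb E\langle R^p\rangle\to\mathbb E\int x^p\,d\mathfrak P$. In particular, $N^{2/3}\mathbb E\langle R^2\rangle$ has a positive finite limit that depends on neither $d$ nor the law of $J$.*

The method also applies to a testing problem. In the block model with parameters $a,b>0$, the $N$ vertices receive independent uniform signs. Two vertices are joined with probability $a/N$ if their signs agree and $b/N$ otherwise. Let $\mathbb P_1$ be the law of this graph, let $\mathbb P_0$ be the Erdős–Rényi law with edge probability $(a+b)/2N$, and let $\mathcal L=d\mathbb P_1/d\mathbb P_0$. Mossel, Neeman and Sly [MNS15] proved that these laws are contiguous if $(a-b)^2<2(a+b)$ and asymptotically singular if $(a-b)^2>2(a+b)$. We treat the case of equality, which is the Kesten–Stigum threshold.

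**Theorem 1.3.** *Suppose $a,b>0$ and $(a-b)^2=2(a+b)$.*

*(a) Uniformly in $s\in[0,1]$, $\mathbb E_0\mathcal L^s\asymp N^{-s(1-s)/12}$.*

*(b) The variable $\big(\frac16\log N\big)^{-1/2}\big(\log\mathcal L\pm\frac1{12}\log N\big)$ converges in law to $\mathcal N(0,1)$, with sign $+$ under $\mathbb P_0$ and sign $-$ under $\mathbb P_1$.*

*(c) The smallest possible sum of the two error probabilities of a test lies between $N^{-1/48}e^{-C\sqrt{\log N}}$ and $CN^{-1/48}$.*

### 1.1. Related work

The limiting free energy density of diluted spin glasses is given by the Mézard–Parisi formula [OAI26a], which does not see the scales studied here. For block models below the threshold, limit laws of the likelihood ratio appear in [BM17, MSS24].

For the SK model, near-critical overlaps were studied by Talagrand [Tal11] and by Dey and Kang [DK26]. The critical spherical model was analyzed by Landon [Lan22]. Cheng, Liu, Shao and Xu [CLSX26] extended the free energy limit laws to a critical window, and to independent disorder with three matching moments and bounded average fourth moment. In the diluted model the normalized couplings have fourth moment of order $N$, so their replacement argument does not apply. Universality of critical autocorrelations between Gaussian and Rademacher couplings is proved in [OAI26b]. Critical reweighting is applied to perceptron models in [DGHL26].

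### 1.2. Main idea: propagating the critical localization

Du and Huang divide the Ising partition function by the spherical one. The second moment of this ratio is a one-dimensional integral over the overlap, which log-concavity localizes at scale $N^{-1/3}$. The cube and the sphere differ by a term of order $NR^4$ in the exponent, and this is negligible at that scale.

We use their idea in two ways. First, log-concavity survives when the disorder is tilted by a power $s\in[0,1]$ of the partition function. This gives access to fractional moments, and hence to variances and testing errors.

Second, the difference between diluted and Gaussian disorder is also quartic. Along an interpolation between them, the derivative consists of overlaps of three or more replicas. These modes are not critical, and a cavity argument shows that they cost $O(1+NR^4)$. The second moment method alone only gives $NR^4\lesssim\log N$, which is too weak for Gronwall's inequality. We close the estimate with a logarithmic differential inequality of Osgood type.

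Gaussian–Poisson interpolations were used at large degree in [GT04, DMS17]. Our cavity computation follows Talagrand's method [Tal11, DK26].

### Notation

Constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on the parameter $\theta$ of §2.1 and on displayed subscripts. In the main theorems they may depend on the model parameters. Throughout, $N$ is large. The matrix $W$ is GOE, with variance $1/N$ off the diagonal and $2/N$ on it. Its eigenvalues are $\omega_1\ge\dots\ge\omega_N$. For a finite set $B$ of replica indices,
$$
\sigma_i^B=\prod_{a\in B}\sigma_i^a,\qquad \sigma_e^B=\prod_{a\in B}\sigma_e^a,\qquad Q_B=\frac1N\sum_{i\le N}\sigma_i^B .
$$

## 2. Proof overview

### 2.1. A family of disorder laws

Fix $\theta\in(0,1)$. A *disorder law* is a pair $(\kappa,\nu)$, where $\kappa\ge0$ and $\nu$ is a finite measure on $[-\theta,\theta]$. Put $m_j=\int x^jd\nu$ for $j\ne2$, and $\lambda=m_2=\kappa+\int x^2d\nu$. We always assume $\lambda\le1$, so $|m_j|\le\theta^{j-2}$ for $j\ge2$.

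Independently for each pair $e$, let $g_e$ be a standard Gaussian and let $\Pi_e$ be a Poisson process of intensity $\nu/N$. Define
$$
L(\sigma)=\prod_e\Big\{\exp\Big(\sqrt{\tfrac\kappa N}\,g_e\sigma_e-\frac{\kappa}{2N}-\frac{m_1\sigma_e}N\Big)\prod_{x\in\Pi_e}(1+x\sigma_e)\Big\},\qquad Z=2^{-N}\sum_\sigma L(\sigma).
$$
From now on $\langle\cdot\rangle$ refers to the measure proportional to $L$. The SK model is the case $\nu=0$. The Viana–Bray model is the case $\kappa=0$, $\nu=d\cdot\mathrm{Law}(\tanh\beta J)$, for which $\log Z=F_N$ and (1.1) reads $\lambda=1$.

Direct calculation gives $\mathbb EL(\sigma)=1$ and $\mathbb EL(\sigma^1)L(\sigma^2)=e^{\lambda(NR^2-1)/2}$. The overlap of two uniform points of the cube has mass function $\pi(q)\le e^{-Nq^2/2-Nq^4/12}$. Together with log-convexity of moments, this yields
$$
\mathbb E\big[Z^2\langle e^{NR^4/12}\rangle\big]\le N+1,\qquad \mathbb EZ^s\ge(N+1)^{-1}\quad(0\le s\le1). \tag{2.1}
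$$
For $s\in[-1,1]$ and a function $f$ of finitely many replicas, set
$$
[f]=\mathbb E\big[Z^s\langle f\rangle\big],\qquad \mathbf Ef=[f]/[1],\qquad\Lambda(s)=\log\mathbb EZ^s .
$$
The main theorems follow from the next statement, in which the superscript SK refers to the law $(1,0)$.

**Theorem 2.1.** *The following hold uniformly over $s\in[0,1]$ and disorder laws with $\lambda=1$.*

*(a) $\mathbf ER^{2p}\lesssim_pN^{-2p/3}$ for every integer $p\ge1$. Also $\mathbb EZ^{-s_0}\le N^C$ for a constant $s_0>0$.*

*(b) If $\varphi$ is a monomial of degree $D$ in the overlaps $R_{a,b}$, then $|\mathbf E\varphi-\mathbf E^{\rm SK}\varphi|\lesssim_\varphi N^{-D/3-c}$.*

*(c) $\Lambda(s)=\Lambda^{\rm SK}(s)+\Theta(s)+O(N^{-c})$, where $\Theta(s)=-\frac12\sum_{j\ge3}\binom sj\big(\log(1-m_j)+m_j\big)$.*

*(d) $\Lambda(s)=-s(1-s)\big(\frac1{12}\log N+O(1)\big)$.*

**Remark 2.2.** The constants do not depend on the mass of $\nu$, so the degree may grow with $N$. We do not treat unbounded couplings or the low-temperature side $\lambda>1$.

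### 2.2. Inputs from the Gaussian model

Let $F^{\rm SK}=\log\big(2^{-N}\sum_\sigma e^{(W\sigma,\sigma)/2}\big)$. We use the following known results.

**Fact 2.3.**

*(a) [DH26a] We have $\operatorname{Var}(F^{\rm SK})=\frac16\log N+O(1)$. In this model, $\mathbb E\langle e^{cN^{1/3}|R|}\rangle\le2$ and $\mathbb E\langle R^2\rangle\gtrsim N^{-2/3}$.*

*(b) [DH26a, Lemma 6.1] For $t\ge0$, $\mathbb P\big(F^{\rm SK}\le\frac N4-\frac{\log N}{12}-t\big)\le2e^{-t^2/\log N}$.*

*(c) [DH26a, Lemma 4.7] Let $\gamma>\omega_1$ solve $\sum_i(\gamma-\omega_i)^{-1}=N$, and put $a_i=\gamma-\omega_i$. There are constants $i_0\ge2$ and $A$ such that, with probability at least $0.9$,*
$$
A^{-1}N^{-2/3}\le a_1\le a_{i_0}\le AN^{-2/3},\qquad\sum_{i\le i_0}a_i^{-1}\ge3N^{2/3},\qquad\sum_{i>i_0}a_i^{-2}\le N^{4/3}/100 .
$$

*(d) [BV13] The largest eigenvalues of $W$ and of $W+e_1e_1^\top$ are both $2+O_{\mathbb P}(N^{-2/3})$.*

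*(e) [DH26b, Theorem 1.1] In the critical SK model, the quenched law of $N^{1/3}R$ converges in distribution to $\mathfrak P$.*

### 2.3. Organization of the proof

- In §3 we localize the overlap in the tilted SK model by critical reweighting.
- In §4 we bound overlaps of three or more replicas by the cavity method.
- In §5 we interpolate from Gaussian to diluted disorder and prove Theorem 2.1.
- In §6 we deduce Theorems 1.1–1.3.

## 3. Critical reweighting of the tilted SK model

In this section the disorder law is $(\lambda,0)$ and $s\in[0,1]$. Put
$$
\beta=\sqrt\lambda,\qquad\delta=1-\lambda,\qquad\rho=(N\delta+N^{2/3})^{-1/2}.
$$

**Proposition 3.1.** *For each integer $p\ge1$, $\mathbf ER^{2p}\lesssim_p\rho^{2p}$. Moreover $\mathbb EZ^{-1}\le N^C$.*

We follow the argument of [DH26a] for $s=0$ and $\lambda=1$. The new difficulty is that the tilted law need not be contiguous to the GOE. We handle this with correlation inequalities in §3.2.

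### 3.1. Reweighted identities and log-concavity

Let $H(x)=\frac\beta2(Wx,x)-\frac{\lambda N}4$. Let $\tilde Z$ and $Z^{\rm sph}$ be the averages of $e^H$ over the cube and over the sphere of radius $\sqrt N$. The variable $\tilde Z$ is $Z$ times an independent mean-one factor coming from the diagonal of $W$. So $\mathbf E$ is unchanged if we tilt by $\tilde Z^s$ instead of $Z^s$.

Write $X=\tilde Z/Z^{\rm sph}$. Let $\mathbb P^\circ,\mathbb E^\circ$ refer to the law of $W$ tilted by $(Z^{\rm sph})^s$. Since $Z^{\rm sph}$ is the average of $\tilde Z$ over rotations of $W$, we have $\mathbb E^\circ X=1$.

For $x,y$ on the sphere with overlap $q$, define
$$
h(q)=\sqrt N\,e^{-Nq^2/2}\,\mathbb E^\circ\big[e^{H(x)+H(y)}(Z^{\rm sph})^{-2}\big].
$$
This depends only on $q$, by rotational invariance. Let $\pi^{\rm sph}(q)\propto(1-q^2)^{(N-3)/2}$ be the overlap density of two uniform points of the sphere. Then
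$$
\mathbb E^\circ\langle g(R)\rangle^{\rm sph}=\int\psi(q)g(q)\,dq,\qquad
\mathbb E^\circ\big[X^2\langle g(R)\rangle\big]=\sum_q\tilde\psi(q)g(q), \tag{3.1}
$$
where $\psi=N^{-1/2}\pi^{\rm sph}e^{Nq^2/2}h$ and $\tilde\psi=N^{-1/2}\pi e^{Nq^2/2}h$. Stirling's formula gives
$$
\psi\lesssim h\ \text{ and }\ \tilde\psi\lesssim h/N\ \text{ for all }q,\qquad\psi\asymp h\ \text{ for }|q|\le N^{-1/4}. \tag{3.2}
$$

**Lemma 3.2.** *The function $h$ is even, $e^{N\delta q^2/2}h$ is log-concave, and $e^{Nq^2/2}h$ is log-convex. Consequently $|(\log h)'(q)|\le N|q|$ and*
$$
h(0)e^{-Nq^2/2}\le h(q)\le h(0)e^{-N\delta q^2/2}.
$$

*Proof.* After a rotation, $xx^\top+yy^\top=NM_q$, where $M_q=(1+q)e_1e_1^\top+(1-q)e_2e_2^\top$. Evenness follows. Also, $e^{Nq^2/2}h(q)$ is proportional to $\mathbb E[(Z^{\rm sph})^{s-2}e^{\beta N\operatorname{tr}(WM_q)/2}]$. This is a Laplace transform in $q$, so it is log-convex.

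By a Gaussian change of measure, $e^{N\delta q^2/2}h(q)$ is proportional to $\mathbb E[Z^{\rm sph}(W+\beta M_q)^{s-2}]$. The function $\log Z^{\rm sph}$ is convex and $s-2<0$, so Prékopa's theorem shows that this expectation is log-concave. ∎

### 3.2. The spectral edge under the tilt

**Lemma 3.3.** *We have $h(0)\gtrsim1/\rho$.*

*Proof.* If $\delta\ge N^{-1/3}$, then $1=\int\psi\lesssim h(0)(N\delta)^{-1/2}$ by Lemma 3.2 and (3.2). Assume now that $\delta<N^{-1/3}$. We will show that
$$
\mathbb P^\circ\big(\langle R^2\rangle^{\rm sph}\le CN^{-2/3}\big)\ge\tfrac12 . \tag{3.3}
$$
Then $\psi$ gives mass at least $1/4$ to an interval of length $O(N^{-1/3})$. Since $\psi\lesssim h(0)$, the lemma follows.

*Step 1: two GOE events.* Let $z=2+C_1N^{-2/3}$, with $C_1$ a large constant. Let $\Phi_r(W)=\operatorname{tr}(z-W)^{-r}$, interpreted as $+\infty$ if $\omega_1\ge z$. Define
$$
\mathcal E_1=\{\Phi_1\le\beta N,\ \Phi_2\le CN^{4/3}\},\qquad
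\mathcal E_2=\{\Phi_1\ge N-CN^{2/3},\ \omega_2\ge2-CN^{-2/3}\}.
$$
Let $\tilde W=W+\beta e_1e_1^\top$. We claim that with probability at least $0.85$, both $\tilde W\in\mathcal E_1$ and $W\in\mathcal E_2$.

By Fact 2.3(c),(d), with this probability the event in (c) holds, $\omega_1=2+O(N^{-2/3})$, $z-\omega_1\ge2AN^{-2/3}$, and $z-\omega_1(\tilde W)\ge2N^{-2/3}$. Then $z\ge\gamma$ and $\Phi_2(W)\le\sum a_i^{-2}\lesssim N^{4/3}$. Moreover,
$$
\tfrac32N^{2/3}\le\sum_i\Big(\frac1{a_i}-\frac1{z-\omega_i}\Big)=N-\Phi_1(W)\le(z-\gamma)\sum_ia_i^{-2}\lesssim N^{2/3},
$$
where the first inequality keeps only the terms $i\le i_0$. Also $\omega_2\ge\omega_1-a_{i_0}$, so $W\in\mathcal E_2$. By interlacing, $\Phi_r(\tilde W)\le\Phi_r(W)+(N^{2/3}/2)^r$. Since $\beta N\ge N-N^{2/3}$, we get $\tilde W\in\mathcal E_1$.

*Step 2: passing to the tilt.* The density of the ordered GOE eigenvalues is log-supermodular. They are therefore associated, by the FKG inequality [KR80]. Both $\mathcal E_2$ and $Z^{\rm sph}$ are increasing in the eigenvalues, so $\mathbb P^\circ(\mathcal E_2)\ge0.85$.

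Tilting the GOE by $Z^{\rm sph}$ produces the spectral law of $\tilde W$. Hence the spectral law under $\mathbb P^\circ$ is that of $\tilde W$ tilted by $(Z^{\rm sph})^{s-1}$.

Diagonalize the lower right $(N-1)\times(N-1)$ block of $\tilde W$. The spectrum of $\tilde W$ is then a function of the corner entry, the ordered eigenvalues of the block, and the absolute values of the other entries of the first row. These three groups are independent and each is associated, so the whole family is associated.

A function of a symmetric matrix that is orthogonally invariant, convex and nondecreasing in the positive semidefinite order is nondecreasing in each of these variables. For the first two groups this follows from monotonicity. For the third, the function is even and convex in each entry. This observation applies to $\Phi_1$, $\Phi_2$ and $Z^{\rm sph}$. Thus $\mathbf 1_{\mathcal E_1}$ and $(Z^{\rm sph})^{s-1}$ are both nonincreasing, and $\mathbb P^\circ(\mathcal E_1)\ge0.85$.

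*Step 3: the Gibbs measure on $\mathcal E_1\cap\mathcal E_2$.* Put $b_i=1/(\beta(z-\omega_i))$. On this event,
$$
N-CN^{2/3}\le\sum b_i\le N,\qquad\sum b_i^2\lesssim N^{4/3},\qquad b_1\asymp b_2\asymp N^{2/3}.
$$
As in [DH26b], the spherical Gibbs measure is, in the eigenbasis of $W$, the law of $(\sqrt{b_i}\xi_i)_i$ conditioned on $T:=\sum b_i\xi_i^2=N$. Here the $\xi_i$ are independent standard Gaussians.

Let $f$ be the density of $T$. The density of $b_1\xi_1^2+b_2\xi_2^2$ is at most $\frac12(b_1b_2)^{-1/2}$, so $\sup f\lesssim N^{-2/3}$.

Next let $V=T-b_1\xi_1^2$. Its mean lies in $[N-CN^{2/3},N-b_1]$ and its variance is $O(N^{4/3})$. By the Cantelli and Chebyshev inequalities, $\mathbb P(0<N-V\le C'N^{2/3})\ge c$ for a large constant $C'$. The density of $b_1\xi_1^2$ is at least $cN^{-2/3}$ on $(0,C'N^{2/3}]$. Hence $f(N)\gtrsim N^{-2/3}$.

Size-biasing a $\chi^2_1$ variable gives a $\chi^2_3$ variable. So $\langle x_i^2\rangle^{\rm sph}=b_if_i(N)/f(N)$, where $f_i$ is the density of $T$ plus an independent $b_i\chi^2_2$. As $\sup f_i\le\sup f$, we obtain $\langle x_i^2\rangle^{\rm sph}\lesssim b_i$. By sign symmetry,
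$$
\langle R^2\rangle^{\rm sph}=N^{-2}\sum_i\big(\langle x_i^2\rangle^{\rm sph}\big)^2\lesssim N^{-2/3}.
$$
This proves (3.3). ∎

### 3.3. Comparing sphere and cube

*Proof of Proposition 3.1.* Integrating Fact 2.3(b) gives $\mathbb E\tilde Z^{-1}\le N^C$ at $\lambda=1$. For smaller $\lambda$, the variable $\tilde Z$ is a conditional expectation of the critical one, and $Z$ is a conditional expectation of $\tilde Z$. Jensen's inequality gives the same bound for both.

Since $\int\psi=1$, Lemma 3.2 and (3.2) show that $h(0)\lesssim\sqrt N$. Let $M=C_2/h(0)$ with $C_2$ large. By Lemma 3.3, $N^{-1/2}\lesssim M\lesssim\rho$. We have $Mh(M)\le\int_0^Mh\lesssim1$, so $h(M)\le h(0)/e$. Log-concavity now gives
$$
h(q)\le e\,h(0)e^{-|q|/M}.
$$
By (3.1) and (3.2),
$$
\mathbb E^\circ\big[X^2\langle R^{2p}\rangle\big]\lesssim_p\rho^{2p}. \tag{3.4}
$$

If $|q|\le N^{-3/10}$ and $|q'-q|\le1/N$, Stirling's formula and Lemma 3.2 give $\tilde\psi(q)=(1+O(N^{-1/5}))\frac2N\psi(q')$. The remaining overlaps contribute $O(e^{-N^c})$ to both expressions in (3.1) with $g=1$. Hence $\mathbb E^\circ(X-1)^2\lesssim N^{-1/5}$. In particular, $\mathbb P^\circ(X<\frac12)\lesssim N^{-1/5}$ and $\mathbb E^\circ X^s\gtrsim1$.

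It remains to remove the weight $X^2$. As in (2.1), $\mathbb E(Z^{\rm sph})^2\le\mathbb E\tilde Z^2\le N+1$ and $\mathbb E(Z^{\rm sph})^s\ge(N+1)^{-1}$. By Hölder's inequality,
$$
\mathbb E^\circ X^{-1/4}\le(N+1)\big(\mathbb E(Z^{\rm sph})^{(4s+1)/3}\big)^{3/4}\big(\mathbb E\tilde Z^{-1}\big)^{1/4}\le N^C.
$$
So for a small constant $\eta$ with $1/\eta$ an integer,
$$
\mathbb E^\circ X^{-3\eta}\le2+\mathbb P^\circ(X<\tfrac12)^{1-12\eta}\big(\mathbb E^\circ X^{-1/4}\big)^{12\eta}\lesssim1.
$$
The exponent $r=(s-2\eta)/(1-\eta)$ lies in $[-3\eta,1]$, so $\mathbb E^\circ X^r\lesssim1$. By Hölder's inequality and (3.4),
$$
\mathbf ER^{2p}=\frac{\mathbb E^\circ[X^s\langle R^{2p}\rangle]}{\mathbb E^\circ X^s}\lesssim\mathbb E^\circ\big[X^2\langle R^{2p/\eta}\rangle\big]^\eta\big(\mathbb E^\circ X^r\big)^{1-\eta}\lesssim_p\rho^{2p}.\qquad∎
$$

## 4. Cavity estimates for multi-overlaps

In this section the disorder law is arbitrary and $s\in[-1,1]$. For an integer $p\ge0$, set
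$$
w=(N^{-2/3}+R^2)^p.
$$
Our goal is the following bound. It is essential that the second constant does not depend on $p$.

**Proposition 4.1.** *For $N\ge N_0(p)$ and every $B$ with $|B|\ge3$,*
$$
N[wQ_B^2]\le C_p[w]+CN[wR^4].
$$

### 4.1. Differentiating in the disorder

**Lemma 4.2.** *Suppose the disorder law on one pair $e$ depends affinely on a parameter, and write $\dot m_j$ for the derivatives of its moments. If $f$ is a function of $k$ replicas, the derivative of $[f]$ is*
$$
\frac1N\sum_{A\subset[k]}\ \sum_{\ell\ge0:\ |A|+\ell\ge2}\dot m_{|B|}\binom{s-k}{\ell}[f\sigma_e^B],\qquad B=A\cup\{k+1,\dots,k+\ell\}.
$$

*Proof.* Adding a point $x$ to $\Pi_e$ changes $Z^s\langle f\rangle$ into
$$
Z^s\Big\langle f\prod_{a\le k}(1+x\sigma^a_e)\Big\rangle(1+x\langle\sigma_e\rangle)^{s-k}
=Z^s\sum_{A,\ell}x^{|B|}\binom{s-k}\ell\langle f\sigma^B_e\rangle .
$$
The series converges because $|x|\le\theta$. In the Poisson differentiation formula, the constant term is subtracted. The linear term is cancelled by the derivative of $e^{-m_1\sigma_e/N}$.

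A Gaussian increment $y\sim\mathcal N(0,v)$ multiplies $L$ by $e^{-v/2}\cosh(y)(1+\sigma_e\tanh y)$. The same expansion shows that it contributes $v$ times the coefficient of $x^2$, up to $O(v^2)$. ∎

We will use the bound $|\binom{s-k}\ell|\le\binom{k+\ell}{\ell}$.

### 4.2. The cavity identity

Let $[\cdot]_t$ refer to the model in which pairs containing $N$ have disorder law $(t\kappa,t\nu)$. Write $\tau^B=\sigma_N^B$. A superscript minus means that site $N$ is omitted, so that $Q_B^-=Q_B-\tau^B/N$. For $g$ depending on $k\ge1$ replicas, Lemma 4.2 gives
$$
\partial_t[g]_t=\sum_{A,\ell}m_{|B|}\binom{s-k}\ell[g\tau^BQ_B^-]_t . \tag{4.1}
$$
The absolute values of the coefficients sum to at most $C^k$. Hence
$$
|\partial_t[g]_t|\le C^k\sup_{|B|\ge2}\big[|g|\,|Q_B^-|\big]_t,\qquad\text{and}\qquad[g]_t\asymp_k[g]\ \text{ if }g\ge0. \tag{4.2}
$$

**Lemma 4.3.** *Let $f$ be a function of $k$ replicas that does not involve site $N$. For $S\subset[k]$ with $|S|\ge2$,*
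$$
\big|[f\tau^S]-m_{|S|}[fQ_S^-]\big|\le C^k\,\mathcal M(f),\qquad\mathcal M(f):=\sup_{t\in[0,1]}\sup_{|B|\ge2}\big[|f|(Q_B^-)^2\big]_t .
$$

*Proof.* At $t=0$ the spins at site $N$ are uniform and independent of the others. So $[g\tau^{S'}]_0=0$ whenever $g$ does not involve site $N$ and $S'\neq\emptyset$. If these involve at most $k+4$ replicas, (4.2) gives
$$
|[g\tau^{S'}]_t|\le C^k\sup_{t',\,|B'|\ge2}\big[|g|\,|Q_{B'}^-|\big]_{t'} . \tag{4.3}
$$
Apply (4.1) to $f\tau^S$. There are three kinds of terms.

- The term $B=S$ is $m_{|S|}[fQ_S^-]_t$. By (4.2), it is within $C^k\mathcal M(f)$ of its value at $t=1$.
- If $\ell\le3$ and $B\ne S$, the bracket is $[fQ_B^-\tau^{S\triangle B}]_t$. By (4.3), its absolute value is at most $C^k\mathcal M(f)$.
- If $\ell\ge4$, use $|\langle f\tau^S\sigma_e^A\rangle\langle\sigma_e\rangle^\ell|\le\langle|f|\rangle\langle\sigma_e\rangle^4$ for each $e=\{i,N\}$. The bracket is then bounded in absolute value by $[|f|Q_{B_0}^-\tau^{B_0}]_t$, where $B_0=\{k+1,\dots,k+4\}$. By (4.3), this is at most $C^k\mathcal M(f)$.

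Sum these bounds and integrate from $t=0$, where $[f\tau^S]_0=0$. ∎

### 4.3. Multi-overlaps are not critical

**Lemma 4.4.** *For any probability measure $\langle\cdot\rangle$ on the cube,*
$$
\langle wQ_B^2\rangle\le\langle wQ_{\{1,2,3,4\}}^2\rangle+\langle wQ_{\{3,4,5,6\}}^2\rangle\quad(|B|\ge4),\qquad
\langle wQ_B^4\rangle\le2\langle wR^4\rangle\quad(|B|\ge2).
$$
*The same holds when site $N$ is omitted throughout, including in $w$.*

*Proof.* Let $\chi$ be a product of spins, and let $\chi^B=\prod_{a\in B}\chi(\sigma^a)$. Put
$$
\alpha_0=\langle w\rangle,\qquad\alpha_1=\langle w\chi^{\{1\}}\rangle,\qquad\alpha_2=\langle w\chi^{\{1,2\}}\rangle,\qquad z=\langle\chi\rangle .
$$
The kernel $w$ is positive semidefinite, being a polynomial in $R$ with nonnegative coefficients. Hence $\alpha_2\ge0$ and $\alpha_1^2\le\alpha_0\alpha_2$.

If $i=|B\cap\{1,2\}|$, then $\langle w\chi^B\rangle=\alpha_iz^{|B|-i}$. Its absolute value is at most $\alpha_2z^2+\alpha_0z^4$ when $|B|\ge4$, and at most $\alpha_2+\alpha_0z^2$ when $|B|\ge2$.

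Averaging the first bound over $\chi=\sigma_{i_1}\sigma_{i_2}$ gives the first claim. Averaging the second over products of four spins gives $\langle wQ_B^4\rangle\le\langle wR^4\rangle+\langle w\rangle\langle R^4\rangle$. Finally, $\langle w\rangle\langle R^4\rangle\le\langle wR^4\rangle$ because both functions increase with $|R|$. ∎

*Proof of Proposition 4.1.* By Lemma 4.4 and relabeling, it suffices to treat $B=S\subset[6]$ with $|S|\in\{3,4\}$. Let $w^-$ be $w$ evaluated at $R^-$, so that $|w-w^-|\le C_pN^{-2/3}w$. Put $f=w^-Q_S^-$ and $U=[w^-(Q_S^-)^2]$.

By symmetry among the sites,
$$
[wQ_S^2]=[wQ_S\tau^S]=[w]/N+[wQ_S^-\tau^S].
$$
The left side is $(1+o(1))U+O([w]/N)$. The last term differs from $[f\tau^S]$ by at most
$$
C_pN^{-2/3}\big[w|Q_S^-|\big]\le C_pN^{-1/3}U+C_p[w]/N .
$$
Since $|m_{|S|}|\le\theta$, Lemma 4.3 with $k=6$ gives
$$
(1-\theta-o(1))U\le C_p[w]/N+C\mathcal M(f).
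$$
For $\varepsilon>0$ we have $|Q_S^-|(Q_B^-)^2\le\varepsilon(Q_S^-)^2+\varepsilon^{-1}(Q_B^-)^4$. Apply Lemma 4.4 at time $t$, and then (4.2) with at most six replicas. This gives
$$
\mathcal M(f)\le C\varepsilon U+C\varepsilon^{-1}\big([wR^4]+[w]/N\big).
$$
Choose $\varepsilon$ small depending only on $\theta$, and absorb the term $C\varepsilon U$. ∎

## 5. From Gaussian to diluted disorder

In this section we prove Theorem 2.1. Given a disorder law with $\lambda=1$, consider the path
$$
(\kappa_u,\nu_u)=\Big(1-u\int x^2d\nu,\ u\nu\Big),\qquad u\in[0,1].
$$
It joins the critical SK model to the given one and keeps $\lambda=1$. Its higher moments are $um_j$. In §§5.1–5.3 all averages refer to the law at time $u$, and all estimates are uniform in $u$.

Since $\sum_e\sigma_e^B=(N^2Q_B^2-N)/2$, Lemma 4.2 gives
$$
\partial_u[f]=\frac12\sum_{j\ge3}m_j\sum_{A\subset[k],\,|A|\le j}\binom{s-k}{j-|A|}\big[f(NQ_B^2-1)\big], \tag{5.1}
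$$
where $B=A\cup\{k+1,\dots,k+j-|A|\}$ has size $j$. The binomial coefficients are $O_k(j^k)$.

Apply (5.1) and Proposition 4.1, first with $f=w$ and $k=2$, and then with $f=1$ and $k=0$. In the second case we use $|\binom sj|\le|s(1-s)|$ for $j\ge2$. For $s\in[-1,1]$ this gives
$$
|\partial_u[w]|\le C_p[w]+CN[wR^4],\qquad|\partial_u\Lambda|\le C|s(1-s)|\,(1+N\mathbf ER^4). \tag{5.2}
$$

### 5.1. A crude tail bound

**Lemma 5.1.** *There are constants $s_0,c_0,C_0>0$ such that $\mathbb EZ^{-s_0}\le N^{C_0}$, and $\mathbf Ee^{2c_0NR^4}\le N^{C_0}$ for all $s\in[0,1]$.*

*Proof.* Let $s\in[-1,0]$. By Jensen's inequality and convexity, $\Lambda(s)\ge0$ and $\mathbf E\log Z=\partial_s\Lambda\le0$. By Jensen's inequality and (2.1),
$$
\tfrac1{12}N\mathbf ER^4+(2-s)\partial_s\Lambda\le\log\mathbf E\big[Z^{2-s}e^{NR^4/12}\big]\le\log(N+1).
$$
So (5.2) gives $\partial_u\Lambda\le C_3|s|(\log N-\partial_s\Lambda)$ for a constant $C_3$.

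Along the curve $s(u)=-e^{-C_3u}$ we have $s'=C_3|s|$. The total derivative of $\Lambda$ along it is therefore at most $C_3\log N$. At $u=0$, Proposition 3.1 gives $\Lambda(-1)\lesssim\log N$. The first claim follows with $s_0=e^{-C_3}$, by Jensen's inequality.

Now let $s\in[0,1]$ and $\eta=s_0/3$. By Hölder's inequality,
$$
\big[e^{\eta NR^4/12}\big]\le\mathbb E\big[Z^2\langle e^{NR^4/12}\rangle\big]^\eta\big(\mathbb EZ^{(s-2\eta)/(1-\eta)}\big)^{1-\eta}\le N^C,
$$
because the last exponent lies in $[-s_0,1]$. Divide by $[1]\ge(N+1)^{-1}$. ∎

### 5.2. Localization at the critical scale

From now on $s\in[0,1]$.

**Lemma 5.2.** *For each integer $p\ge1$, $\mathbf ER^{2p}\lesssim_pN^{-2p/3}$.*

*Proof.* Since $\mathbf ER^4\,\mathbf Ew\le\mathbf E[wR^4]$, (5.2) implies
$$
|\partial_u\log\mathbf Ew|\le C_p+CN\frac{\mathbf E[wR^4]}{\mathbf Ew}. \tag{5.3}
$$
We use this inequality twice.

*Step 1: a polynomial gain over $N^{-1/4}$.* Put $\Psi=N^{p/2}w$. Then $\Psi\le(1+\sqrt NR^2)^p\le C_p'e^{c_0NR^4}$. Jensen's inequality under the measure weighted by $\Psi$, together with Lemma 5.1, gives
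$$
c_0N\frac{\mathbf E[wR^4]}{\mathbf Ew}\le\log\frac{\mathbf E[\Psi e^{c_0NR^4}]}{\mathbf E\Psi}\le\log\frac{C_p'N^{C_0}}{\mathbf E\Psi}=:T(u).
$$
By (5.3), $T'\ge-C_p-C_4T$, where $C_4$ does not depend on $p$. Proposition 3.1 gives $T(0)\ge\frac p6\log N-O_p(1)$. Therefore $T(u)\ge e^{-C_4}\frac p6\log N-O_p(1)$, which implies
$$
\mathbf E(\sqrt NR^2)^p\lesssim_pN^{C_0-pe^{-C_4}/6}.
$$
As $p$ is arbitrary, $\mathbf E\mathbf 1\{NR^4>1\}$ decays faster than any power of $N$.

*Step 2: the sharp scale.* We have $N^{-2p/3}\le w\le2^p$. By Step 1,
$$
N\mathbf E[wR^4]\le\mathbf Ew+2^pN\,\mathbf E\mathbf 1\{NR^4>1\}\le2\mathbf Ew .
$$
Now (5.3) reads $|\partial_u\log\mathbf Ew|\le C_p$. The lemma follows from Proposition 3.1. ∎

Lemmas 5.1 and 5.2 prove Theorem 2.1(a).

### 5.3. Exact comparison

Let $\varphi$ be a monomial of degree $D\ge0$ in the overlaps of $k$ replicas.

**Lemma 5.3.** *For $S\subset[k+j]$ with $|S|=j\ge3$, we have $N\mathbf E[|\varphi|Q_S^2]\lesssim_\varphi N^{-D/3}$ and*
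$$
N\mathbf E[\varphi Q_S^2]=\frac{\mathbf E\varphi}{1-um_j}+O_\varphi\big(C^jN^{-D/3-1/6}\big).
$$

*Proof.* For $D\ge1$ we have $|\varphi|\le N^{D/3}\sum_{a<b\le k}(N^{-2/3}+R_{a,b}^2)^D$. The first claim thus follows from Proposition 4.1 and Lemma 5.2. For $D=0$, use $p=0$ in Proposition 4.1.

For the second claim, let $\|\cdot\|_r$ denote the $L^r$ norm for the measure $[\cdot]_t/[1]$. Expanding in products of spins shows that
$$
\langle(Q_B^-)^8\rangle\le\langle(R^-)^8\rangle\quad(|B|\ge2),\qquad
\langle(Q_S^-)^2\rangle\le\langle(Q_{\{1,2,3\}}^-)^2\rangle+\langle(Q_{\{1,2,3,4\}}^-)^2\rangle .
$$
The right sides involve at most four replicas. So (4.2), Proposition 4.1 and Lemma 5.2 give, uniformly in $t$, $B$ and $S$,
$$
\|Q_B^-\|_8\lesssim N^{-1/3},\quad\|Q_S^-\|_2\lesssim N^{-1/2},\quad\|\varphi^-\|_4\lesssim_\varphi N^{-D/3},\quad\|\varphi-\varphi^-\|_2\lesssim_\varphi N^{-D/3-2/3}.
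$$
Take $f=\varphi^-Q_S^-$. By Hölder's inequality, $N\mathcal M(f)/[1]\lesssim_\varphi N^{-D/3-1/6}$.

By symmetry among the sites, $N\mathbf E[\varphi Q_S^2]=\mathbf E\varphi+N\mathbf E[\varphi Q_S^-\tau^S]$. The norm bounds also show that, up to errors $O_\varphi(N^{-D/3-1/6})$, the last term equals $N\mathbf E[f\tau^S]$, and $N\mathbf E[fQ_S^-]$ equals $N\mathbf E[\varphi Q_S^2]$. The claim now follows from Lemma 4.3 and $|um_j|\le\theta$. ∎

*Proof of Theorem 2.1(b),(c).* In (5.1), use the second estimate of Lemma 5.3 for $j\le c'\log N$ and the first for larger $j$. If $c'$ is small, the total error is $O_\varphi(N^{-D/3-c})[1]$. Vandermonde's identity gives $\sum_A\binom{s-k}{j-|A|}=\binom sj$. Hence
$$
\partial_u[\varphi]=\zeta(u)[\varphi]+O_\varphi(N^{-D/3-c})[1],\qquad\zeta(u)=\frac12\sum_{j\ge3}\binom sjm_j\Big(\frac1{1-um_j}-1\Big).
$$
The case $\varphi=1$ gives $\partial_u\Lambda=\zeta(u)+O(N^{-c})$. Since $\int_0^1\zeta=\Theta(s)$, this proves (c).

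In the derivative of the ratio $[\varphi]/[1]$, the two terms containing $\zeta$ cancel. Since $|\mathbf E\varphi|\lesssim_\varphi N^{-D/3}$, what remains is $O_\varphi(N^{-D/3-c})$. This proves (b). ∎

### 5.4. Fractional moments

*Proof of Theorem 2.1(d).* By (5.2) and Lemma 5.2, $\Lambda(s)=\Lambda^{\rm SK}(s)+O(s(1-s))$. It remains to treat the SK model.

Consider the laws $(\lambda,0)$, with $\delta$ and $\rho$ as in §3, and put $y=\mathbf ER^2$. Lemma 4.2 gives
$$
\partial_\lambda\Lambda=-\tfrac14s(1-s)(Ny-1).
$$
Apply Lemma 4.3 with $f=R^-$ and $S=\{1,2\}$. By Lemma 4.4, (4.2) and Proposition 3.1, we have $\mathcal M(f)\lesssim\rho^3[1]$. Since $y=1/N+\mathbf E[R^-\tau^S]$ and $\rho^2\gtrsim1/N$, we obtain $\delta y=1/N+O(\rho^3)$.

Thus $Ny=\delta^{-1}+O(N^{-1/2}\delta^{-5/2})$ for $\delta\ge N^{-1/3}$. For smaller $\delta$, Proposition 3.1 gives $Ny\lesssim N^{1/3}$. Therefore $\int_0^1Ny\,d\lambda=\frac13\log N+O(1)$. Since $\Lambda=0$ at $\lambda=0$, the result follows. ∎

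## 6. Proofs of the main theorems

### 6.1. The free energy

Put $v=\frac16\log N$.

**Lemma 6.1.** *Let $\lambda=1$. Then $(\log Z+v/2)/\sqrt v\xrightarrow d\mathcal N(0,1)$. Under the disorder law tilted by $Z$, the same holds for $(\log Z-v/2)/\sqrt v$.*

*Proof.* Let $Y_N$ be the first variable. Theorem 2.1(d) at $s=z/\sqrt v$ gives $\mathbb Ee^{zY_N}\to e^{z^2/2}$ for every $z\ge0$.

The laws of $Y_N$ tilted by $e^{Y_N}$ therefore have moment generating functions converging near zero to that of $\mathcal N(1,1)$. Undoing the tilt on compactly supported test functions shows that $Y_N$ converges vaguely to $\mathcal N(0,1)$, and hence weakly.

For the second variable, apply the same argument to its negative, with $s=1-z/\sqrt v$. ∎

*Proof of Theorem 1.1.* Part (b) is Lemma 6.1. The estimate of the mean follows by dividing Theorem 2.1(d) by $s$ and letting $s\downarrow0$.

For the variance, note that $\operatorname{Var}(\log Z)=\Lambda''(0)$. The bounds $\mathbb EZ=1$ and $\mathbb EZ^{-s_0}\le N^C$ imply $\mathbb E\exp(2|\log Z|/\log N)\lesssim1$. Now $\Lambda'''(s)$ is the third cumulant of $\log Z$ under the tilt by $Z^s$. So it is $O(\log^3N)$ for $0\le s\le1/\log N$. The same holds for $\Lambda^{\rm SK}$, and the first three derivatives of $\Theta$ are bounded.

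Let $\Delta=\Lambda-\Lambda^{\rm SK}-\Theta$ and $\epsilon=N^{-c/3}$, with $c$ as in Theorem 2.1(c). Then
$$
\Delta''(0)=\frac{\Delta(2\epsilon)-2\Delta(\epsilon)+\Delta(0)}{\epsilon^2}+O(\epsilon\log^3N)=o(1).
$$
The diagonal of $W$ contributes $\frac12$ to the variance of $F^{\rm SK}$. Therefore
$$
\operatorname{Var}(F_N)=\operatorname{Var}(F^{\rm SK})-\tfrac12+\Theta''(0)+o(1),
$$
and Fact 2.3(a) completes the proof. ∎

### 6.2. The overlap distribution

*Proof of Theorem 1.2.* Fix $k$. Under $\mathbb E\langle\cdot\rangle$, the vector $N^{1/3}(R_{1,2},R_{3,4},\dots,R_{2k-1,2k})$ is a sample of size $k$ from $\mu_N$.

In the SK model, this vector converges in law to a sample from $\mathfrak P$, by Fact 2.3(e). By Fact 2.3(a), its mixed moments converge, and the limit has an exponential moment. The limit is thus determined by its moments.

By Theorem 2.1(b) with $s=0$, the mixed moments in the Viana–Bray model have the same limits. This proves (b), where positivity comes from Fact 2.3(a). It also proves convergence in law of the sample. Convergence of samples of every size is equivalent to convergence in distribution of the random measures, which gives (a). ∎

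### 6.3. Testing at the Kesten–Stigum threshold

*Proof of Theorem 1.3.* Put $d=(a+b)/2$ and $\vartheta=(a-b)/(a+b)$. Consider the disorder law with $\kappa=0$ and with $\nu$ a point mass of size $d$ at $\vartheta$. It has $\lambda=d\vartheta^2=1$. Its disorder is a multigraph $\Gamma$ with $\mathrm{Poisson}(d/N)$ multiplicities. The variable $Z(\Gamma)$ is the likelihood ratio of the block model with Poisson multiplicities of means $a/N$ and $b/N$.

Let $G$ be the simple graph underlying $\Gamma$. Let $|G|$ be its number of edges, and let $r$ be the number of surplus edges of $\Gamma$. Comparing the two likelihoods factor by factor gives
$$
|\log\mathcal L(G)-\log Z(\Gamma)|\lesssim1+|G|/N+r. \tag{6.1}
$$
Under either hypothesis, the right side is tight. Also, the law of $G$ is within $o(1)$ in total variation of the corresponding $\mathbb P_i$, because edge probabilities of order $1/N$ change by $O(N^{-2})$. Thus (b) follows from Lemma 6.1.

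For (a), fix a simple graph $G_0$. For each constant $C$, the explicit Poisson and Bernoulli probabilities give
$$
\mathbb P_0(G_0)=\mathbb P(\Gamma=G_0)\,e^{O(1+|G_0|/N)},\qquad
\mathbb E\big[e^{Cr};G=G_0\big]=\mathbb P(\Gamma=G_0)\,e^{O(|G_0|/N)} .
$$
By (6.1), graphs with at most $C'N$ edges therefore make comparable contributions to $\mathbb E_0\mathcal L^s$ and to $\mathbb EZ^s$. For large $C'$, the other graphs have probability at most $e^{-N}$ under all four laws. By Hölder's inequality, they contribute at most $e^{-N}$ to either moment. Part (a) now follows from Theorem 2.1(d).

Finally, the optimal error is
$$
\mathbb E_0\min(1,\mathcal L)=\mathbb E_0\big[\mathcal L^{1/2}e^{-|\log\mathcal L|/2}\big].
$$
The upper bound in (c) is (a) at $s=\frac12$. For the lower bound, apply (a) at $s=\frac12\pm(\log N)^{-1/2}$. It shows that $|\log\mathcal L|/\sqrt{\log N}$ has a bounded exponential moment under the tilt by $\mathcal L^{1/2}$. So $|\log\mathcal L|\le C\sqrt{\log N}$ with tilted probability at least $\frac12$. The error is therefore at least $cN^{-1/48}e^{-C\sqrt{\log N}}$. ∎

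## References

[Asp08] T. Aspelmeier. Free-energy fluctuations and chaos in the Sherrington–Kirkpatrick model. *Phys. Rev. Lett.* 100, 2008.

[BM17] D. Banerjee and Z. Ma. Optimal hypothesis testing for stochastic block models with growing degrees. arXiv:1705.05305.

[BV13] A. Bloemendal and B. Virág. Limits of spiked random matrices I. *Probab. Theory Related Fields* 156, 2013.

[CLSX26] Y. Cheng, S.-H. Liu, Q.-M. Shao and J.-Y. Xu. Critical-window fluctuations and disorder universality for the Sherrington–Kirkpatrick model. arXiv:2609.07446.

[DGHL26] H. Du, S. Gong, B. Huang and Z. Li. Free energy fluctuations of symmetric perceptron models up to and including criticality. arXiv:2610.31736.

[DH26a] H. Du and B. Huang. Fluctuations of the Sherrington–Kirkpatrick free energy at critical temperature. arXiv:2607.02172.

[DH26b] H. Du and B. Huang. Overlap distribution of the critical Sherrington–Kirkpatrick model. arXiv:2608.08752.

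[DK26] P. S. Dey and T. Kang. Fluctuations for the Sherrington–Kirkpatrick spin glass model near the critical temperature. arXiv:2603.05636.

[DMS17] A. Dembo, A. Montanari and S. Sen. Extremal cuts of sparse random graphs. *Ann. Probab.* 45, 2017.

[GT04] F. Guerra and F. L. Toninelli. The high temperature region of the Viana–Bray diluted spin glass model. *J. Stat. Phys.* 115, 2004.

[Kös06] H. Kösters. Fluctuations of the free energy in the diluted SK-model. *Stochastic Process. Appl.* 116, 2006.

[KR80] S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities I. *J. Multivariate Anal.* 10, 1980.

[Lan22] B. Landon. Free energy fluctuations of the two-spin spherical SK model at critical temperature. *J. Math. Phys.* 63, 2022.

[MNS15] E. Mossel, J. Neeman and A. Sly. Reconstruction and estimation in the planted partition model. *Probab. Theory Related Fields* 162, 2015.

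[MSS24] E. Mossel, A. Sly and Y. Sohn. Weak recovery, hypothesis testing, and mutual information in stochastic block models and planted factor graphs. arXiv:2406.15957.

[OAI26a] OpenAI. The Mézard–Parisi formula for diluted spin glasses. Preprint, github.com/openai/math, 2026.

[OAI26b] OpenAI. Functional universality of critical SK autocorrelations. Preprint, github.com/openai/math, 2026.

[PRS93] G. Parisi, F. Ritort and F. Slanina. Critical finite-size corrections for the Sherrington–Kirkpatrick spin glass. *J. Phys. A* 26, 1993.

[Tal11] M. Talagrand. *Mean Field Models for Spin Glasses, Volume II.* Springer, 2011.

[VB85] L. Viana and A. J. Bray. Phase diagrams for dilute spin glasses. *J. Phys. C* 18, 1985.
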